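\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A Proof of the Path Partition Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For a graph $G$, let $\tau(G)$ be the largest number of vertices on a path of $G$. The Path Partition Conjecture, which goes back to Lov\'asz and Mih\'ok in 1981, asserts that if $a$ and $b$ are positive integers with $\tau(G)=a+b$, then $V(G)$ has a partition $(A,B)$ with $\tau(G[A])\le a$ and $\tau(G[B])\le b$. Its directed analogue was recently refuted by Ai, Wang and Zhao. We prove the conjecture for all graphs and all $a$ and $b$. It follows that $\lceil\tau(G)/n\rceil$ colours suffice to colour the vertices of any graph $G$ so that no monochromatic path has more than $n$ vertices, as conjectured by Frick and Bullock.
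\end{abstract}

\section{Introduction}\label{sec:intro}

Graphs in this paper are finite, simple and undirected. We write $|P|$ for the \emph{order} of a path $P$, that is, its number of vertices. The \emph{inner} vertices of a path are those other than its ends. For $k\ge3$, a \emph{$k$-cycle} is a cycle with exactly $k$ vertices. The \emph{detour order} $\tau(G)$ of a graph $G$ is the largest order of a path of $G$, and is $0$ if $G$ has no vertices. For $Y\subseteq V(G)$, we abbreviate the detour order of the induced subgraph $G[Y]$ to $\tau(Y)$, and we denote by $N(Y)$ the set of vertices outside $Y$ which have a neighbour in $Y$. We put $N(v)=N(\{v\})$, and $d(u,v)$ is the distance between $u$ and $v$ in $G$. An \emph{$(a,b)$-partition} of $G$ is a partition $(A,B)$ of $V(G)$ with $\tau(A)\le a$ and $\tau(B)\le b$. The parts of a partition are allowed to be empty.

The chromatic number of a graph $G$ is at most $\tau(G)$. In other words, $V(G)$ can be split into $\tau(G)$ sets of detour order at most $1$. It is natural to ask whether the detour order can be shared out in any other prescribed proportion. This question was discussed by Lov\'asz and Mih\'ok in 1981, and the following conjecture was published by Laborde, Payan and Xuong~\cite{LPX}. It is known as the Path Partition Conjecture (PPC); see~\cite{Frick} for a survey.

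\begin{conjecture}\label{conj:PPC}
If $G$ is a graph and $a$ and $b$ are positive integers with $\tau(G)=a+b$, then $G$ has an $(a,b)$-partition.
\end{conjecture}

By symmetry we may take $a\le b$. A series of papers established Conjecture~\ref{conj:PPC} for $a\le8$ (see~\cite{WDFO,Frick}), and de Wet and Frick~\cite{WF} recently settled the case $a=9$. The conjecture is also known for claw-free graphs~\cite{DFclaw}, for connected weakly pancyclic graphs~\cite{DFB}, and for graphs with $n$ vertices and detour order $n-p$, where $p\le3$ or $n\ge p(10p-3)$~\cite{FS}. For arbitrary graphs, Dunbar, Frick and Bullock~\cite{DFB} showed that a maximal set $A$ with $\tau(A)\le a$ satisfies $\tau(G-A)\le b+a/3$. A proof of the conjecture was announced in a preprint of 2014~\cite{Sethuraman}, but the later literature~\cite{WDFO,WF} treats the problem as open, and we use nothing from that preprint.

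Two natural strengthenings of the PPC are false. The first concerns \emph{$P_{a+1}$-kernels}, which are sets $K$ with $\tau(K)\le a$ such that every vertex outside $K$ is adjacent to an end of a path of order $a$ in $G[K]$. Such a set and its complement form an $(a,b)$-partition, and it was conjectured that $P_{a+1}$-kernels always exist~\cite{BHM}. Aldred and Thomassen~\cite{AT} found a counterexample. The second is the analogue of the PPC for digraphs, called the Directed Path Partition Conjecture. Ai, Wang and Zhao~\cite{AWZ} recently showed that it fails already for $a=1$, and pointed out that their examples leave the undirected problem untouched.

We show that Conjecture~\ref{conj:PPC} itself is true.

\begin{theorem}\label{thm:main}
Let $a$ and $b$ be positive integers. Every graph $G$ with $\tau(G)\le a+b$ has an $(a,b)$-partition.
\end{theorem}

The complete graph $K_{a+b+1}$ shows that the bound $a+b$ cannot be raised. The \emph{$n$-detour chromatic number} $\chi_n(G)$, introduced by Chartrand, Geller and Hedetniemi~\cite{CGH}, is the least number of sets of detour order at most $n$ into which $V(G)$ can be partitioned. Part~\ref{it:chi} of the next result was conjectured by Frick and Bullock~\cite{FB}, and holds with equality for complete graphs.

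\begin{corollary}\label{cor:main}
The following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:multi} If $a_1,\dots,a_k$ are positive integers and $G$ is a graph with $\tau(G)\le a_1+\dots+a_k$, then $V(G)$ has a partition $(A_1,\dots,A_k)$ with $\tau(A_i)\le a_i$ for every $i$.
\item\label{it:chi} For every graph $G$ and every positive integer $n$, we have $\chi_n(G)\le\lceil\tau(G)/n\rceil$.
\item\label{it:sym} The Directed Path Partition Conjecture holds for symmetric digraphs.
\end{enumerate}
\end{corollary}

Here is an outline of the proof. We argue by induction, using a relaxation of path kernels which we call reducible sets. As with a kernel, every neighbour of a reducible set $U$ must be adjacent to an end of a path of order $a$ inside $U$. However, this path may use vertices which will be placed in $B$, provided that these vertices have no neighbours outside $U$. We show that a smallest counterexample has no reducible set, and then that every non-empty graph has one. For the second step, consider the distance layers from a vertex, and take the first layer which contains a path $Q$ of order $a+1$. If the vertices of this layer have no common ancestor nearby, then the earlier layers form a reducible set. Otherwise we slide a subpath of fixed order along $Q$ and try to close it into an $a$-cycle through a common ancestor $z$. The vertex set of such a cycle is reducible. If every attempt fails, then, apart from one borderline case, we obtain an $(a-1)$-cycle and an $(a+1)$-cycle which use the same two edges at $z$. Either one of them can be corrected inside $N(z)$, or the longer one together with $N(z)$ is reducible, with $z$ as its only vertex in $B$.

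The proof is self-contained, but three of its ingredients are borrowed. Reducible sets generalise the semikernels studied by Dunbar and Frick~\cite{DFkernel}. The idea of extending both ends of a path into a maximal set of bounded detour order is found in~\cite{DFB}. Finally, distance layers have been applied to the PPC before (see~\cite{BDDF,Frick}), and closing a path in a layer through a breadth-first search tree is a standard way of finding cycles of a prescribed length, used by Bondy and Simonovits~\cite{BS} and by Verstra\"ete~\cite{Verstraete}.

Section~\ref{sec:reduction} introduces reducible sets and gives the induction step. Section~\ref{sec:layers} studies a long path inside a distance layer. We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:proof}, and close with some remarks and questions in Section~\ref{sec:remarks}.

\section{The reduction}\label{sec:reduction}

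Let $a$ be a positive integer. We call a non-empty set $U\subseteq V(G)$ \emph{$a$-reducible} if it has the following two properties:
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{it:R1} there is a partition $(U_A,U_B)$ of $U$ such that $\tau(U_A)\le a$, $\tau(U_B)\le a$, and no vertex of $U_B$ has a neighbour outside $U$;
\item\label{it:R2} every vertex of $N(U)$ is adjacent to an end of a path of $G[U]$ of order at least $a$.
\end{enumerate}
The \emph{$P_{a+1}$-semikernels} of~\cite{DFkernel} are the special case $U_B=\emptyset$. For example, the vertex set of an $a$-cycle is $a$-reducible with $U_B=\emptyset$.

Our first lemma is the induction step. It allows us to delete a reducible set together with its neighbourhood.

\begin{lemma}\label{lem:reduce}
Let $1\le a\le b$, let $G$ be a graph with $\tau(G)\le a+b$, and let $U$ be an $a$-reducible set of $G$. If $G'=G-(U\cup N(U))$ has an $(a,b)$-partition, then so does $G$.
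\end{lemma}

\begin{proof}
Choose an $(a,b)$-partition $(A',B')$ of $G'$ with $|A'|$ as large as possible. For every $v\in B'$, the graph $G[A'\cup\{v\}]$ has a path of order $a+1$, since otherwise we could move $v$ to $A'$. This path contains $v$, and at least $a/2$ of its vertices lie on one side of $v$. Hence there is a path $P_v$ of $G[A']$ with $|P_v|\ge a/2$ whose first vertex is adjacent to $v$.

Let $(U_A,U_B)$ be as in~\ref{it:R1}, and put
\[
A=U_A\cup A'\qquad\text{and}\qquad B=U_B\cup N(U)\cup B'.
\]
There is no edge between $U$ and $V(G')$, so $\tau(A)\le a$. Suppose that $G[B]$ has a path $Q$ of order $b+1$. There is no edge between $U_B$ and $N(U)\cup B'$, and $\tau(U_B)\le a\le b$. Hence $V(Q)\subseteq N(U)\cup B'$. Since $\tau(B')\le b$, the path $Q$ contains a vertex $w\in N(U)$. Let $x$ and $y$ be the ends of $Q$; they are distinct because $b\ge1$. In each of the following cases we find a path of order greater than $a+b$.

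\emph{Case 1: $x$ or $y$ belongs to $N(U)$.} As $Q$ avoids $U$, property~\ref{it:R2} lets us extend $Q$ at that end by $a$ vertices of $U$.

\emph{Case 2: $x,y\in B'$, and $P_x$ and $P_y$ are vertex-disjoint.} Extending $Q$ by $P_x$ at $x$ and by $P_y$ at $y$ gives a path of order at least $a/2+(b+1)+a/2$.

\emph{Case 3: $x,y\in B'$, and $P_x$ and $P_y$ share a vertex.} Then $G[A']$ contains a path, possibly of order $1$, from a neighbour of $x$ to a neighbour of $y$. Together with $Q$ it forms a cycle of order at least $b+2$ which contains $w$ and avoids $U$. Delete an edge of this cycle at $w$, and use~\ref{it:R2} to extend the resulting path at $w$ by $a$ vertices of $U$.

All three cases contradict $\tau(G)\le a+b$. Therefore $\tau(B)\le b$.
\end{proof}

We have noted that an $a$-cycle gives a reducible set. The next lemma shows that an $(a+1)$-cycle also gives one, if the graph is sufficiently sparse near one of its vertices.

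\begin{lemma}\label{lem:seal}
Let $a\ge4$ and let $G$ be a graph with no $a$-cycle. Let $C$ be an $(a+1)$-cycle of $G$, let $u,z,u'$ be consecutive vertices of $C$, and let $s$ and $s'$ be the ends of the path $M=C-\{u,z,u'\}$. Suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{it:far} $d(z,s)=d(z,s')=2$, and $d(z,v)\ge3$ for every inner vertex $v$ of $M$;
\item\label{it:iso} every vertex of $N(z)$ which is adjacent to $s$ or $s'$ is isolated in $G[N(z)]$.
\end{enumerate}
Then $U=V(C)\cup N(z)$ is $a$-reducible.
\end{lemma}

\begin{proof}
Every vertex of $U$ lies on $C$ or is adjacent to $z$, and so it is an end of a path of $G[U]$ which contains all the vertices of $C$. This gives~\ref{it:R2}.

Put $U_B=\{z\}$ and $U_A=V(M)\cup N(z)$. All neighbours of $z$ lie in $U$, so to verify~\ref{it:R1} it remains to show that every path $P$ of $G[U_A]$ has order at most $a$. If $V(P)\subseteq N(z)$, then $|P|\le a-2$, because a path of order $a-1$ in $G[N(z)]$ would form an $a$-cycle with $z$. We may therefore assume that $P$ contains a vertex of $M$.

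Let $I$ be the set of vertices of $N(z)$ which have a neighbour on $M$. By~\ref{it:far} and~\ref{it:iso}, a vertex of $I$ has no neighbours in $U_A$ other than $s$ and $s'$. Thus $V(M)\cup I$ is the vertex set of a component of $G[U_A]$, and $V(P)\subseteq V(M)\cup I$. If $P$ has at most two vertices in $I$, then $|P|\le|M|+2=a$.

Suppose that $P$ has at least three vertices in $I$. Each of them forms a component of $P-\{s,s'\}$ on its own, and $P-\{s,s'\}$ has at most three components. Hence, up to reversal, $P=v_1sv_2s'v_3$ with $v_1,v_2,v_3\in I$. Now $zv_1sv_2z$ is a $4$-cycle, so $a\ne4$, and $|P|=5\le a$.
\end{proof}

\section{The layers}\label{sec:layers}

In this section $G$ is a connected graph with a fixed vertex $r$, and
\[
L_i=\{v\in V(G):d(r,v)=i\}
\]
is the $i$th \emph{layer}. The ends of an edge lie in the same layer or in consecutive layers. Thus $d(z,v)\ge j-i$ whenever $z\in L_i$, $v\in L_j$ and $i\le j$. If equality holds, we call $z$ an \emph{ancestor} of $v$. In that case every shortest path from $z$ to $v$ consists of one vertex from each of $L_i,\dots,L_j$, and all its vertices are ancestors of $v$. A \emph{common ancestor} of a set of vertices is an ancestor of each of them. Note that $r$ is a common ancestor of $V(G)$.

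We shall use breadth-first search trees with one additional property. For $z\in V(G)$, a \emph{$z$-tree} is a spanning tree $T$ of $G$, rooted at $z$, such that
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{it:T1} for every vertex $v$, the path of $T$ from $z$ to $v$ is a shortest path of $G$;
\item\label{it:T2} if $d(z,s)=2$ and the parent of $s$ in $T$ is isolated in $G[N(z)]$, then every neighbour of $s$ in $N(z)$ is isolated in $G[N(z)]$.
\end{enumerate}
To obtain a $z$-tree, let every vertex other than $z$ choose as its parent a neighbour which is closer to $z$, where a vertex at distance $2$ from $z$ chooses a non-isolated vertex of $G[N(z)]$ whenever it can.

Given a $z$-tree $T$, let $T[v,v']$ be the path of $T$ from $v$ to $v'$. For $v\ne z$, the \emph{branch} $\beta(v)$ of $v$ is the neighbour of $z$ on $T[z,v]$. The following lemma records two basic facts about branches.

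\begin{lemma}\label{lem:tree}
Let $h\ge1$, let $z\in L_{j-h}$ be a common ancestor of a non-empty set $Y\subseteq L_j$, and let $T$ be a $z$-tree.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:path} If $v,v'\in Y$ and $\beta(v)\ne\beta(v')$, then $T[v,v']$ has $2h-1$ inner vertices, all of which lie in $L_0\cup\dots\cup L_{j-1}$. It contains the subpath $\beta(v)\,z\,\beta(v')$ and no further vertex of $N(z)$.
\item\label{it:const} If $\beta$ is constant on $Y$, then $Y$ has a common ancestor in $L_{j-h+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in Y$. By~\ref{it:T1}, the path $T[z,v]$ is a shortest path, so it consists of one vertex from each of $L_{j-h},\dots,L_j$. Its only vertex in $N(z)$ is $\beta(v)$, which is an ancestor of $v$ in $L_{j-h+1}$. This proves~\ref{it:const}. If $\beta(v)\ne\beta(v')$, then $T[z,v]$ and $T[z,v']$ meet only in $z$ and their union is $T[v,v']$. This proves~\ref{it:path}.
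\end{proof}

For a path $Q=q_0q_1\dots q_a$ of order $a+1$ and a positive integer $h$ with $2h\le a$, let
\[
W_h(Q)=\{q_0,\dots,q_{2h}\}\cup\{q_{a-2h},\dots,q_a\}.
\]
The two sets on the right may overlap. We aim to find a reducible set when $Q$ lies in a layer, $2h<a$, and $W_h(Q)$ has a common ancestor $h$ layers earlier. The case $h=2$ needs its own argument, which always produces an $a$-cycle.

\begin{lemma}\label{lem:two}
Let $a\ge5$ and let $Q=q_0q_1\dots q_a$ be a path of $G[L_j]$. If $W_2(Q)$ has a common ancestor $z\in L_{j-2}$, then $G$ has an $a$-cycle.
\end{lemma}

\begin{proof}
Suppose that $G$ has no $a$-cycle. Fix a $z$-tree and put $\ell=a-4\ge1$. For every $q\in W_2(Q)$, the vertex $\beta(q)$ lies in $L_{j-1}$ and is adjacent to both $q$ and $z$. For $0\le i\le4$, write
\[
x_i=q_i,\qquad y_i=q_{i+\ell},\qquad c_i=\beta(x_i).
\]
If $\beta(y_i)\ne c_i$, then $z\,c_i\,q_i\dots q_{i+\ell}\,\beta(y_i)\,z$ is a cycle of order $\ell+4=a$. Hence
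\begin{equation}\label{eq:same}
\beta(y_i)=c_i\qquad\text{for }0\le i\le4.
\end{equation}
In particular, $c_i$ is adjacent to $x_i$, $y_i$ and $z$. If $c_i=c_{i+2}$ for some $i\le2$, then $c_i\,q_i\dots q_{i+2+\ell}\,c_i$ is again a cycle of order $\ell+4$. Hence
\begin{equation}\label{eq:diff}
c_0\ne c_2,\qquad c_1\ne c_3,\qquad c_2\ne c_4.
\end{equation}

If $\ell\in\{1,2\}$, then~\eqref{eq:same} gives $c_0=c_2$, contrary to~\eqref{eq:diff}. If $\ell=3$, then $a=7$, and~\eqref{eq:same} gives $\beta(q_6)=c_3=c_0$ and $\beta(q_4)=c_1$. Since $c_1\ne c_3$, we obtain the $7$-cycle $q_0\,c_0\,q_6\,q_5\,q_4\,c_1\,q_1\,q_0$, a contradiction.

Thus $\ell\ge4$. The subpath $R=q_4\dots q_\ell$ runs from $x_4$ to $y_0$ and has order $a-7$. The eight vertices $x_0,\dots,x_3,y_1,\dots,y_4$ are distinct and do not lie on $R$. In each of the following four cases we give a path $S$ of order $7$, disjoint from $R$, whose first vertex is adjacent to $y_0$ and whose last vertex is adjacent to $x_4$.

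\emph{Case 1: $c_0=c_4$.} Since $c_0\ne c_2$, we can take $S=y_1\,y_2\,c_2\,x_2\,x_1\,x_0\,c_0$.

\emph{Case 2: $c_0$, $c_1$ and $c_4$ are distinct.} Take $S=y_1\,c_1\,x_1\,x_0\,c_0\,z\,c_4$.

\emph{Case 3: $c_0$, $c_3$ and $c_4$ are distinct.} Take $S=c_0\,z\,c_4\,y_4\,y_3\,c_3\,x_3$.

\emph{Case 4: $c_0\ne c_4$ and $c_1,c_3\in\{c_0,c_4\}$.} Since $c_1\ne c_3$, we can write $\{1,3\}=\{k,m\}$ with $c_k=c_0$ and $c_m=c_4$. By~\eqref{eq:diff}, the vertices $c_0$, $c_2$ and $c_4$ are distinct. Take $S=c_0\,x_k\,x_2\,c_2\,y_2\,y_m\,c_4$.

These cases cover all possibilities, and in each of them $R$ and $S$ form an $a$-cycle, a contradiction.
\end{proof}

We now come to the central lemma of the paper, which deals with every $h<a/2$.

\begin{lemma}\label{lem:slide}
Let $h\ge1$ and $a>2h$, and let $Q=q_0q_1\dots q_a$ be a path of $G[L_j]$. If $W_h(Q)$ has a common ancestor $z\in L_{j-h}$, then $G$ has an $a$-reducible set.
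\end{lemma}

\begin{proof}
Keeping $Q$ fixed, we may assume that $h$ is the smallest positive integer for which $W_h(Q)$ has a common ancestor in $L_{j-h}$. We may also assume that $G$ has no $a$-cycle. If $h=1$, then $z\,q_0\dots q_{a-2}\,z$ is an $a$-cycle, and if $h=2$, then Lemma~\ref{lem:two} gives an $a$-cycle. Hence $h\ge3$.

Fix a $z$-tree $T$ and put $\ell=a-2h\ge1$. Suppose that $q_m,q_n\in W_h(Q)$, where $m<n$ and $\beta(q_m)\ne\beta(q_n)$. By Lemma~\ref{lem:tree}\ref{it:path}, the paths $q_m\dots q_n$ and $T[q_m,q_n]$ form a cycle of order $n-m+2h$, which we denote by $C(m,n)$. As there is no $a$-cycle, it follows that
\begin{equation}\label{eq:period}
\beta(q_i)=\beta(q_{i+\ell})\qquad\text{for }0\le i\le2h.
\end{equation}
Since $W_{h-1}(Q)\subseteq W_h(Q)$, the minimality of $h$ and Lemma~\ref{lem:tree}\ref{it:const} show that $\beta$ is not constant on $W_h(Q)$. By~\eqref{eq:period}, it is not constant on $\{q_0,\dots,q_{2h}\}$ either. Choose $i$ with $0\le i<2h$ such that the branches
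\[
u=\beta(q_i)=\beta(q_{i+\ell})\qquad\text{and}\qquad u'=\beta(q_{i+1})=\beta(q_{i+1+\ell})
\]
are distinct. In particular, $\ell\ge2$. We therefore have the cycles
\[
C^+=C(i,\,i+1+\ell)\qquad\text{and}\qquad C^-=C(i+1,\,i+\ell),
\]
of orders $a+1$ and $a-1$, respectively. Both contain the subpath $uzu'$. Every vertex of $Q$ is at distance at least $h\ge3$ from $z$, so by Lemma~\ref{lem:tree}\ref{it:path} neither cycle contains a vertex of $N(z)\setminus\{u,u'\}$.

If $u$ and $u'$ were adjacent, then replacing $uzu'$ by $uu'$ in $C^+$ would give an $a$-cycle. If $u$ had a neighbour $v\in N(z)\setminus\{u,u'\}$, then replacing $uz$ by $uvz$ in $C^-$ would give an $a$-cycle, and the same applies to $u'$. Hence $u$ and $u'$ are isolated in $G[N(z)]$.

Let $M=C^+-\{u,z,u'\}$. The ends of $M$ are at distance $2$ from $z$, and their parents in $T$ are $u$ and $u'$. Every inner vertex of $M$ lies on $Q$ or has depth at least $3$ in $T$, so it is at distance at least $3$ from $z$. Thus $C^+$ satisfies condition~\ref{it:far} of Lemma~\ref{lem:seal}, and by~\ref{it:T2} it satisfies condition~\ref{it:iso}. Therefore $V(C^+)\cup N(z)$ is $a$-reducible.
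\end{proof}

When $a=2h$, the cycle $C^-$ is no longer available. In this borderline case, we use an edge inside $N(z)$ to lengthen paths in the earlier layers instead.

\begin{lemma}\label{lem:border}
Let $h\ge2$ and $a=2h$. Suppose that $\tau(L_j)>a$ and that $L_j$ has a common ancestor $z\in L_{j-h}$. Then $G$ has an $a$-reducible set, or the set $U=L_0\cup\dots\cup L_{j-1}$ satisfies~\ref{it:R2}.
\end{lemma}

\begin{proof}
Assume that $G$ has no $a$-reducible set, and hence no $a$-cycle. Fix a $z$-tree $T$ and a path $Q$ of order $a+1$ in $G[L_j]$. If $\beta$ were constant on $V(Q)$, then $W_{h-1}(Q)$ would have a common ancestor in $L_{j-h+1}$ by Lemma~\ref{lem:tree}\ref{it:const}, and Lemma~\ref{lem:slide} with $h-1$ in place of $h$ would give an $a$-reducible set. Thus $Q$ has an edge $qq'$ such that $u=\beta(q)$ and $u'=\beta(q')$ are distinct.

The edge $qq'$ and the path $T[q,q']$ form a cycle $C$ of order $2h+1=a+1$ which contains $uzu'$. As there is no $a$-cycle, $u$ and $u'$ are not adjacent. By~\ref{it:T1}, the cycle $C$ satisfies condition~\ref{it:far} of Lemma~\ref{lem:seal}; note that for $h=2$ the path $C-\{u,z,u'\}$ is $qq'$ and has no inner vertices. If both $u$ and $u'$ were isolated in $G[N(z)]$, then condition~\ref{it:iso} would hold by~\ref{it:T2}, and there would be an $a$-reducible set. By symmetry, we may therefore assume that $u$ has a neighbour $v\in N(z)\setminus\{u,u'\}$. Since $h\ge2$, the vertices $z$, $u$ and $v$ belong to $U$.

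For $w\in L_j$, let $P_w$ be the path of $T$ from the parent of $w$ to $\beta(w)$. It has order $h-1$, it lies in $U$, and all its vertices have branch $\beta(w)$. Let $R$ and $R'$ be the reverses of $P_q$ and $P_{q'}$, so that $R$ starts at $u$ and $R'$ starts at $u'$. For $w\in L_j$, define
\[
S_w=
\begin{cases}
P_w\,v\,z\,R' & \text{if }\beta(w)=u,\\
P_w\,u\,z\,R' & \text{if }\beta(w)=v,\\
P_w\,z\,v\,R & \text{if }\beta(w)\notin\{u,v\}.
\end{cases}
\]
In each line, the three pieces other than $z$ have three different branches, so they are vertex-disjoint. Hence $S_w$ is a path of $G[U]$ of order $2(h-1)+2=a$, and its first vertex is adjacent to $w$. Since $N(U)=L_j$, this proves~\ref{it:R2}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first combine the lemmas of Section~\ref{sec:layers} to show that reducible sets always exist. No assumption on the detour order is needed for this.

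\begin{proposition}\label{prop:exists}
For every positive integer $a$, every non-empty graph $G$ has an $a$-reducible set.
\end{proposition}

\begin{proof}
An $a$-reducible set of a component of $G$ is $a$-reducible in $G$, so we may assume that $G$ is connected. If $G$ has only one vertex, then $V(G)$ is $a$-reducible. Otherwise, any single vertex forms a $1$-reducible set, and the ends of any edge form a $2$-reducible set. So let $a\ge3$.

Fix a vertex $r$ and define the layers as in Section~\ref{sec:layers}. There is no edge between distinct layers whose indices have the same parity. If $\tau(L_i)\le a$ for every $i$, then the partition into even and odd layers shows that $V(G)$ satisfies~\ref{it:R1}, and~\ref{it:R2} holds vacuously.

Otherwise, let $j$ be the least index with $\tau(L_j)>a$. Then $j\ge1$. Put $U=L_0\cup\dots\cup L_{j-1}$, so that $N(U)=L_j$. By the choice of $j$, the set $U$ satisfies~\ref{it:R1} with
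\[
U_A=L_{j-1}\cup L_{j-3}\cup\cdots\qquad\text{and}\qquad U_B=L_{j-2}\cup L_{j-4}\cup\cdots.
\]
Let $h$ be the least non-negative integer such that $L_j$ has a common ancestor $z\in L_{j-h}$. It exists because $r$ is a common ancestor, and $h\ge1$ because $|L_j|\ge2$. There are three cases.

\emph{Case 1: $2h<a$.} Apply Lemma~\ref{lem:slide} to any path of order $a+1$ in $G[L_j]$.

\emph{Case 2: $2h=a$.} Then $h\ge2$, since $a\ge3$. By Lemma~\ref{lem:border}, either $G$ has an $a$-reducible set, or $U$ satisfies~\ref{it:R2} and is itself $a$-reducible.

\emph{Case 3: $2h>a$.} Fix a $z$-tree $T$. By Lemma~\ref{lem:tree}\ref{it:const} and the minimality of $h$, the function $\beta$ is not constant on $L_j$. Thus for every $w\in L_j$ there is a vertex $w'\in L_j$ with $\beta(w')\ne\beta(w)$. By Lemma~\ref{lem:tree}\ref{it:path}, the inner vertices of $T[w,w']$ form a path of $G[U]$ of order $2h-1\ge a$, one end of which is adjacent to $w$. Hence $U$ satisfies~\ref{it:R2} and is $a$-reducible.
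\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By symmetry, we may assume that $a\le b$. We fix $a$ and $b$ and use induction on $|V(G)|$. The statement is trivial if $G$ has no vertices. Otherwise $G$ has an $a$-reducible set $U$ by Proposition~\ref{prop:exists}. The graph $G-(U\cup N(U))$ has fewer vertices than $G$ and has detour order at most $a+b$, so it has an $(a,b)$-partition. By Lemma~\ref{lem:reduce}, so does $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part~\ref{it:multi} is trivial for $k=1$. For $k\ge2$, apply Theorem~\ref{thm:main} with $a=a_1$ and $b=a_2+\dots+a_k$, and partition the second part by induction on $k$. For a non-empty graph, part~\ref{it:chi} is the case $k=\lceil\tau(G)/n\rceil$ and $a_1=\dots=a_k=n$ of part~\ref{it:multi}. Finally, in a symmetric digraph the reverse of every arc is an arc, so its directed paths are exactly the paths of its underlying graph. Thus~\ref{it:sym} follows from Theorem~\ref{thm:main}.
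\end{proof}

\section{Further remarks}\label{sec:remarks}

\begin{remark}\label{rem:kernels}
Proposition~\ref{prop:exists} becomes false if we insist that $U_B=\emptyset$. Indeed, if $U$ is a $P_{a+1}$-semikernel of $G$ and $K$ is a $P_{a+1}$-kernel of $G-(U\cup N(U))$, then $U\cup K$ is a $P_{a+1}$-kernel of $G$. So if semikernels always existed, then by induction so would kernels, contrary to~\cite{AT}.
\end{remark}

\begin{remark}\label{rem:algorithm}
For $a\le b$, the proof constructs the partition without reference to $b$. Besides computing distances and trees, it makes polynomially many searches for an $a$-cycle or for a path of order $a+1$ in an induced subgraph. Here we use that in Lemma~\ref{lem:reduce} it is enough to move vertices from $B'$ to $A'$ one at a time, for as long as $\tau(A')\le a$ can be maintained. Each search can be carried out by colour-coding~\cite{AYZ}. Hence an $(a,b)$-partition of an $n$-vertex graph of detour order at most $a+b$ can be found in time $2^{O(a)}n^{O(1)}$.
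\end{remark}

Theorem~\ref{thm:main} gives only upper bounds on the detour orders of the two parts. The Strong Path Partition Conjecture asks for equality in both. It is known when $\min\{a,b\}\le9$~\cite{WDFO,WF}, and our argument does not decide it.

\begin{question}\label{q:strong}
If $a$ and $b$ are positive integers and $\tau(G)=a+b$, does $V(G)$ always have a partition $(A,B)$ with $\tau(A)=a$ and $\tau(B)=b$?
\end{question}

The proof of Lemma~\ref{lem:reduce} uses the fact that a path can be traversed in either direction, and by~\cite{AWZ} Theorem~\ref{thm:main} does not extend to all digraphs. An approximate form might still do so. Write $\lambda(D)$ for the largest order of a directed path of a digraph $D$.

\begin{question}\label{q:directed}
Does every digraph $D$ have a vertex partition $(A,B)$ such that $\lambda(D[A])$ and $\lambda(D[B])$ are both at most $(1/2+o(1))\lambda(D)$, where the error term tends to $0$ as $\lambda(D)\to\infty$?
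\end{question}

\end{document}
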